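\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{float}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\algrenewcommand{\algorithmicrequire}{\textbf{Input:}}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title{A Short Proof of a Constant-Factor Maximin Share Guarantee\\ for Subadditive Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Li and Sun recently proved that $n$ agents with subadditive valuations can all receive an $\Omega(1/\log^* n)$ fraction of their maximin share (MMS), and asked whether a constant fraction is possible. We give a short proof that a $1/30$-MMS allocation always exists. The same proof recovers the exact factor of Li and Sun for every $n$.

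\medskip

The agents place random bids on the goods, and an agent who wins too little draws a new bid. A doubling lemma, proved by a one-paragraph induction, shows that $N$ independent bids are exponentially unlikely to lose to one another all at once. A union bound then shows that the resampling can serve every agent. The argument needs no amplification theorem and no tower recurrence. Apart from the minimax theorem, the only result we import is Feige's rounding theorem, and it affects only the value of the constant.
\end{abstract}

\section{Introduction}

Suppose that $m$ indivisible goods are to be shared among $n$ agents. The \emph{maximin share} (MMS) of an agent is the value she can secure by dividing the goods into $n$ bundles and taking the worst one~\cite{Bud11}. It is not always possible to give all agents their full shares~\cite{KPW18}, so one looks for an $\alpha$-MMS allocation, in which each agent gets an $\alpha$ fraction of hers. A constant $\alpha$ is achievable for additive~\cite{KPW18}, submodular~\cite{BK20}, and XOS valuations~\cite{GHS+22}.

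For subadditive valuations, the known guarantees tend to zero as the instance grows. The best is the $\Omega(1/\log^* n)$ bound of Li and Sun~\cite{LS26}. Their proof serves the agents in layers. It starts from a partial-allocation theorem of Seddighin and Seddighin~\cite{SS25}, proves an amplification theorem for later layers, and solves a tower recurrence to count the layers. This suggests the following question.
\begin{quote}
Once only a small constant fraction of the agents is unserved, can one more layer serve all of them?
\end{quote}
We show that it can. This shortens the proof and removes the dependence on $n$.

\subsection{Main results}

\paragraph{A constant approximation.}
Our main result is the following.

\begin{theorem}[Subadditive valuations]\label{thm:main}
Every instance with $n$ agents and subadditive valuations has a $1/30$-MMS allocation. The factor can be raised to $1/14$ if $n<1806$, and to $1/6$ if $n<6$.
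\end{theorem}

The two bounds for small $n$ were observed by Feige~\cite{Fei25}, and our proof yields them along the way. Theorem~\ref{thm:main} contains the main theorem of Li and Sun at full strength. Let $\log_2^*n$ be the least $r\ge0$ with $n\le E_r$, where $E_0=1$ and $E_{r+1}=2^{E_r}$. Let $D(n)$ be the least power of two that is at least $1+\log_2^*n$.

\begin{corollary}[{\cite[Theorem~1.1]{LS26}}]\label{cor:ls}
Every instance with $n\ge2$ agents and subadditive valuations has an $\alpha(n)$-MMS allocation, where
\[
 \alpha(n)=\frac1{4D(n)-2}>\frac1{8(1+\log_2^*n)}.
\]
\end{corollary}

\paragraph{Serving all agents in one layer.}
The new ingredient is the following statement.

\begin{theorem}[One layer suffices]\label{thm:layer}
Suppose that each of $u\ge1$ agents has a subadditive valuation and $272u$ pairwise disjoint sets of value at least one. Then some allocation gives every agent value at least $1/2$.
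\end{theorem}

By itself, Theorem~\ref{thm:layer} gives a $1/815$-MMS allocation (Remark~\ref{rem:direct}). We use additional layers and rounding only to improve this constant, so that it matches or exceeds $\alpha(n)$ for every $n$. Table~\ref{tab:results} compares the guarantees.

\begin{table}[H]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
\textbf{Source} & \textbf{Layers} & \textbf{MMS guarantee}\\
\midrule
Seddighin and Seddighin~\cite{SS25}, Feige~\cite{Fei25} & $O(\log\log n)$ & $\Omega(1/\log\log n)$\\
Li and Sun~\cite{LS26} & $1+\log_2^*n$ & $\Omega(1/\log^*n)$\\
This paper (Theorem~\ref{thm:main}) & $5$ & $1/30$\\
This paper (Remark~\ref{rem:direct}) & $1$, no rounding & $1/815$\\
\bottomrule
\end{tabular}
\caption{MMS guarantees for subadditive valuations.}\label{tab:results}
\end{table}

\subsection{Technical overview}

\paragraph{One bidding lemma.}
An agent can bid by imitating $k$ samples of her competition on her cheapest valuable set. By symmetry, she then fails to win half its value with probability at most $1/(k+1)$. The minimax theorem makes this strategy independent of the competition (Lemma~\ref{lem:bid}). This one lemma supplies the bids for every layer. In particular, it implies the partial-allocation theorem of~\cite{SS25} in a few lines.

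\paragraph{Doubling and resampling.}
To prove Theorem~\ref{thm:layer}, we let a losing agent replace her bid by a fresh one. If this happens $N$ times, then each of the $N$ discarded bids loses to the sum of all other bids drawn. These $N$ events are dependent, since each bid is part of the competition for the rest.

Lemma~\ref{lem:double} removes the bids one at a time. It replaces a bid by \emph{two} independent copies, and treats both as fixed competition. Either copy can play the part of the original, which multiplies the probability of the event by at least $3/2$. After $N$ steps the probability is still at most one, so it was at most $(2/3)^N$ at the start. For $N=8u$, this is small enough for a union bound over the numbers of bids discarded by the $u$ agents.

\subsection{Related work}

\paragraph{General subadditive valuations.}
Ghodsi et al.~\cite{GHS+22} proved an $\Omega(1/\log m)$ guarantee and showed that no factor above $1/2$ is possible. Bounds depending only on $n$ followed in~\cite{SS24,FH25,SS25,Fei25,LS26}. The outer framework of our proof comes from this line of work. It builds overlapping half-MMS bundles in layers~\cite{SS24,SS25} and separates them by Feige's rounding theorem~\cite{Fei25}. Our first four layers are those of~\cite{SS25}, with the count $2,6,42,1806$ recorded in~\cite{Fei25}. Li and Sun~\cite{LS26} also prove sharper constants for $q$-partitioning and XOS valuations, which our results do not imply.

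\paragraph{Bidding and resampling.}
The symmetry argument in Lemma~\ref{lem:bid} goes back to Feige~\cite{Fei09}. Imitating the competing bids is a known device for subadditive valuations~\cite{FFGL13,CC23}. MacRury et al.~\cite{MNP+26} use integer bids raised by one, and reprove the theorem of~\cite{SS25} from several samples of the competition and a fixed point. Neogi, Pashkovich, and Swamy~\cite{NPS24} use minimax arguments to obtain bidding strategies. Li and Sun~\cite{LS26} apply this to MMS, obtaining bids of bounded size that succeed with constant probability against any fixed, small competition. Lemma~\ref{lem:bid} combines these ideas. Drawing all future bids in advance follows the resampling table of Moser and Tardos~\cite{MT10}. To our knowledge, Lemma~\ref{lem:double} and its use to bound the resampling are new.

\section{Preliminaries}

\subsection{Model and solution concepts}

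Let $M$ be the set of goods and $m=|M|$. Agent $i$ has a valuation $v_i:2^M\to\R_{\ge0}$. All valuations satisfy $v_i(\varnothing)=0$, are monotone, and are \emph{subadditive}, meaning that $v_i(S\cup T)\le v_i(S)+v_i(T)$. With $n$ agents, the MMS of agent $i$ is
\[
 \mu_i=\max_{(P_1,\ldots,P_n)}\ \min_{j}\,v_i(P_j),
\]
where the maximum is over partitions of $M$ into $n$ possibly empty bundles. An \emph{allocation} is a tuple $(A_i)$ of pairwise disjoint bundles. It is an \emph{$\alpha$-MMS allocation} if $v_i(A_i)\ge\alpha\mu_i$ for all $i$. Leftover goods can be handed out arbitrarily. A \emph{$D$-multi-allocation} is a tuple of bundles in which no good appears more than $D$ times.

We use the following special case of Sion's minimax theorem~\cite{Sio58}. If $X$ and $Y$ are nonempty compact convex subsets of normed spaces, and $f:X\times Y\to\R$ is continuous and affine in each argument, then $\min_X\max_Y f=\max_Y\min_X f$.

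\subsection{Large goods and overlapping bundles}

A \emph{working instance} for a target $\alpha>0$ has $r\ge1$ agents. Each of them has $r$ pairwise disjoint sets of value at least one, and values every single good below $\alpha$. The following reduction is standard~\cite{GHS+22}.

\begin{lemma}\label{lem:reduce}
Suppose that every working instance for $\alpha$ with at most $n$ agents has an allocation giving all agents value at least $\alpha$. Then every instance with $n$ agents has an $\alpha$-MMS allocation.
\end{lemma}
\begin{proof}
Set aside the agents with $\mu_i=0$, and scale the other valuations so that $\mu_i=1$. While a remaining agent values a remaining good at $\alpha$ or more, give her that good and remove both. If $r\ge1$ agents remain, then at most $n-r$ goods were removed. Each remaining agent therefore has $r$ untouched bundles in a partition attaining $\mu_i$, so what remains is a working instance.
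\end{proof}

\begin{theorem}[{Feige~\cite[Theorem~1]{Fei25}}]\label{thm:round}
Let $D\ge2$ be a power of two, and let $(B_i)$ be a $D$-multi-allocation. Suppose that $v_i(\{g\})\le\delta_i$ for all $i$ and all $g\in B_i$, where $\delta_i\ge0$. Then there is an allocation $(A_i)$ with
\[
 v_i(A_i)\ge\frac{v_i(B_i)-(D-1)\delta_i}{D}\qquad\text{for every }i.
\]
\end{theorem}

\section{Subadditive valuations: resampling the losing bids}

We first construct random bids, then prove the doubling lemma and Theorem~\ref{thm:layer}, and finally assemble the layers. An allocation \emph{serves} an agent if it gives her value at least $1/2$.

A \emph{bid} is a vector $x\in\Z_{\ge0}^M$, and its \emph{size} is $|x|=\sum_{g\in M}x(g)$. A bid $x$ of agent $i$ \emph{loses to} a bid $c$ if
\[
 v_i(\{g\in M:x(g)>c(g)\})<1/2.
\]
Two facts follow directly from this definition.
\begin{itemize}
\item[(F1)] A bid that loses to $c$ also loses to every $c'$ with $c'\ge c$ coordinatewise.
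\item[(F2)] If each agent $i$ places a bid $x_i$, the sets $A_i=\{g:x_i(g)>\sum_{j\ne i}x_j(g)\}$ are pairwise disjoint. This allocation serves every agent whose bid does not lose to the sum of the other bids.
\end{itemize}

\subsection{A bid that rarely loses}

\begin{lemma}\label{lem:bid}
Suppose that an agent has $n\ge1$ pairwise disjoint sets of value at least one. Let $k\ge1$ be an integer and let $B\ge0$. Then she has a random bid $x$ with $\E|x|\le m+kB/n$ such that
\[
 \Prb[x\text{ loses to }c]\le\frac1{k+1}
\]
for every random bid $c$ that is independent of $x$ and satisfies $\E|c|\le B$.
\end{lemma}

\begin{proof}
The distributions on bids with mean size at most $a$ form a convex subset of $\ell^1(\Z_{\ge0}^M)$. It is closed by Fatou's lemma. It is compact because only finitely many bids have size at most $s$, and the other bids have total probability at most $a/s$. The losing probability is continuous and bilinear in the two distributions. By the minimax theorem, we may therefore choose the distribution of $x$ after seeing that of $c$.

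By disjointness, one of the agent's $n$ sets, say $W$, satisfies $\E\sum_{g\in W}c(g)\le B/n$. Put $c_0=c$, and let $c_1,\ldots,c_k$ be independent copies of $c$. Bid
\[
 x(g)=1+c_1(g)+\cdots+c_k(g)\quad\text{for }g\in W,
\]
and zero elsewhere. Then $\E|x|\le m+kB/n$. For $0\le j\le k$, let
\[
 S_j=\Bigl\{g\in W:c_j(g)\le\sum_{l\ne j}c_l(g)\Bigr\}.
\]
At a given good, at most one $c_j$ exceeds the sum of the others, so any two of the sets $S_j$ cover $W$. By subadditivity, at most one of them has value below $1/2$. By symmetry, $S_0$ has value below $1/2$ with probability at most $1/(k+1)$. Finally, $S_0=\{g:x(g)>c(g)\}$ because bids are integral.
\end{proof}

\begin{corollary}[Seddighin and Seddighin~\cite{SS25}]\label{cor:partial}
Let $k,u\ge1$ be integers. If each of $u$ agents has $ku$ pairwise disjoint sets of value at least one, then some allocation serves all but at most $u/(k+1)$ of them.
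\end{corollary}
\begin{proof}
Let the agents bid independently as in Lemma~\ref{lem:bid}, with $n=ku$ and $B=(u-1)um$. Each bid has mean size at most $m+(u-1)m=um$, so the sum of any $u-1$ bids has mean size at most $B$. The allocation in (F2) thus leaves at most $u/(k+1)$ agents unserved in expectation.
\end{proof}

\subsection{Many bids rarely lose together}

In the next lemma, each bid belongs to a specified agent, and an agent may own several bids.

\begin{lemma}[Doubling]\label{lem:double}
Let $x_1,\ldots,x_N$ be independent random bids, each always of size at most $b$. Suppose that each $x_j$ loses with probability at most $1/2$ to any fixed bid of size at most $B$. Then every fixed bid $c$ with $|c|+2Nb\le B$ satisfies
\[
 \Prb\Bigl[\text{every }x_j\text{ loses to }c+\sum_{l\ne j}x_l\Bigr]\le\Bigl(\frac23\Bigr)^N.
\]
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. Let $y,y'$ be two fresh independent copies of $x_N$. Let $F$ and $F'$ be the event in the statement with $y$ and $y'$, respectively, in place of $x_N$. Conditional on $x_1,\ldots,x_{N-1}$, these events are independent and have a common probability $p$. Moreover $p\le1/2$, since $F$ requires $y$ to lose to $c+x_1+\cdots+x_{N-1}$, a fixed bid of size at most $B$. Thus $F\cup F'$ has conditional probability $2p-p^2\ge\frac32p$, and averaging gives
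\[
 \Prb[F\cup F']\ge\tfrac32\,\Prb[F].
\]
Now condition on $y,y'$ instead, and put $c'=c+y+y'$, so that $|c'|+2(N-1)b\le B$. If $F\cup F'$ occurs, then by (F1) every $x_j$ with $j<N$ loses to $c'+\sum_{l<N,\,l\ne j}x_l$. The induction hypothesis gives $\Prb[F\cup F']\le(2/3)^{N-1}$. Hence $\Prb[F]\le(2/3)^N$.
\end{proof}

\subsection{From doubling to a single layer}

\begin{proof}[Proof of Theorem~\ref{thm:layer}]
Let $b=16m$, $N=8u$, and $B=17ub=272um$. Apply Lemma~\ref{lem:bid} to agent $i$ with $n=272u$ and $k=3$. Her bid has mean size at most $4m$, so its size exceeds $b$ with probability at most $1/4$. When it does, replace it by the zero bid, and call the resulting distribution $\sigma_i$. A bid drawn from $\sigma_i$ has size at most $b$. It loses to any fixed bid of size at most $B$ with probability at most $\frac14+\frac14=\frac12$.

Run Algorithm~\ref{alg:resample}. If it makes fewer than $N$ replacements, it ends with no losing agent, and (F2) gives an allocation serving everyone. We show that this has positive probability.

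\begin{algorithm}[H]
\caption{Resampling the losing bids}\label{alg:resample}
\begin{algorithmic}[1]
\Require Bid distributions $\sigma_1,\ldots,\sigma_u$ and a limit $N$.
\State Draw independent bids $x_{i,s}\sim\sigma_i$ for $1\le i\le u$ and $1\le s\le N+1$.
\State Set $t_i=0$ for all $i$. The \emph{current bid} of agent $i$ is $x_{i,t_i+1}$.
\While{$\sum_it_i<N$ and some current bid loses to the sum of the other current bids}
 \State Choose the first agent $i$ with such a bid, and replace it by increasing $t_i$ by one.
\EndWhile
\State \Return the current bids.
\end{algorithmic}
\end{algorithm}

Fix a vector $t\in\Z_{\ge0}^u$ with $\sum_it_i=N$, and consider the $N+u$ bids $x_{i,s}$ with $s\le t_i+1$. Let $F_t$ be the event that each of the $N$ bids with $s\le t_i$ loses to the sum of the other $N+u-1$. This event is defined by the table of bids alone. If the algorithm ends with counters $t$, then each of these $N$ bids was replaced after losing to a sum of some of the others. So $F_t$ occurs, by (F1).

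To bound $\Prb[F_t]$, condition on the $u$ bids $x_{i,t_i+1}$ and let $c$ be their sum. The other $N$ bids remain independent with their original distributions, and $|c|+2Nb\le17ub=B$. Lemma~\ref{lem:double} gives $\Prb[F_t]\le(2/3)^{8u}$. The number of vectors $t$ is
\[
 \binom{N+u-1}{u-1}\le\binom{9u}{u}\le(9e)^u.
\]
Since $9e<25<(3/2)^8$, the probability of making $N$ replacements is at most $(9e)^u(2/3)^{8u}<1$.
\end{proof}

\subsection{Completing the allocation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D=2$ if $n<6$, let $D=4$ if $6\le n<1806$, and let $D=8$ otherwise. The claimed factor is $\alpha=1/(4D-2)$. By Lemma~\ref{lem:reduce}, it suffices to consider a working instance for $\alpha$ with $r\le n$ agents.

We construct up to five allocations, called \emph{layers}. Each layer may use all the goods, and involves only the agents not served by an earlier layer. If at most $r/k$ such agents remain, then Corollary~\ref{cor:partial} gives a layer that leaves at most $r/(k(k+1))$. Taking $k=1,2,6,42$ in turn leaves at most
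\[
 \frac r2,\qquad\frac r6,\qquad\frac r{42},\qquad\frac r{1806}
\]
agents unserved. Since $1806\ge272$, Theorem~\ref{thm:layer} serves all remaining agents in a fifth layer. Two layers already suffice if $r<6$, and four suffice if $r<1806$. In every case we use at most $D$ layers.

Let $B_i$ be the bundle of agent $i$ in the layer that serves her. Then $(B_i)$ is a $D$-multi-allocation with $v_i(B_i)\ge1/2$. Theorem~\ref{thm:round}, with $\delta_i=\alpha$, gives an allocation in which every agent has value at least
\[
 \frac{1/2-(D-1)\alpha}{D}=\alpha.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ls}]
We have $D(2)=2$, $D(n)=4$ for $3\le n\le16$, and $D(n)\ge8$ for $n\ge17$. In these three ranges, $\alpha(n)$ is at most $1/6$, $1/14$, and $1/30$, respectively, and Theorem~\ref{thm:main} achieves these factors. The displayed inequality follows from $D(n)<2(1+\log_2^*n)$.
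\end{proof}

\begin{remark}[A constant without layers or rounding]\label{rem:direct}
Let $\alpha=1/815$ and consider a working instance for $\alpha$ with $r$ agents. Cut each set of value at least one greedily into pieces, adding goods to a piece until its value reaches $2\alpha$. Each piece has value below $3\alpha$. After at most $271$ pieces have been removed, the rest of the set still has value at least $1-813\alpha=2\alpha$, so we obtain at least $272$ pieces. Every agent thus has $272r$ disjoint sets of value at least $2\alpha$. Theorem~\ref{thm:layer}, applied to the valuations $v_i/(2\alpha)$, gives every agent value at least $\alpha$. With Lemma~\ref{lem:reduce}, this proves a $1/815$-MMS guarantee using neither Corollary~\ref{cor:partial} nor Theorem~\ref{thm:round}.
\end{remark}

\section{Conclusion}

A bidding lemma, a doubling lemma, and a union bound give a constant MMS guarantee for subadditive valuations. This answers the main open question of Li and Sun~\cite{LS26}. It also answers their question about $q$-partitioning valuations with $q=o(n)$, since those valuations are subadditive.

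The optimal factor lies between $1/30$ and $1/2$. We have not optimized the constant $272$ in Theorem~\ref{thm:layer}. Lowering it to $42$ would save a layer and give $1/14$ for all $n$. Our bid distributions come from the minimax theorem, and we leave open whether a constant-factor allocation can be computed efficiently with demand queries.

\begin{thebibliography}{MNP{\textsuperscript{+}}26}

\bibitem[BK20]{BK20}
S.~Barman and S.~K. Krishnamurthy.
Approximation algorithms for maximin fair division.
\emph{ACM Transactions on Economics and Computation}, 8(1), 2020.

\bibitem[Bud11]{Bud11}
E.~Budish.
The combinatorial assignment problem: Approximate competitive equilibrium from equal incomes.
\emph{Journal of Political Economy}, 119(6):1061--1103, 2011.

\bibitem[CC23]{CC23}
J.~Correa and A.~Cristi.
A constant factor prophet inequality for online combinatorial auctions.
In \emph{STOC}, 2023.

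\bibitem[Fei09]{Fei09}
U.~Feige.
On maximizing welfare when utility functions are subadditive.
\emph{SIAM Journal on Computing}, 39(1):122--142, 2009.

\bibitem[Fei25]{Fei25}
U.~Feige.
From multi-allocations to allocations, with subadditive valuations.
arXiv:2506.21493, 2025.

\bibitem[FFGL13]{FFGL13}
M.~Feldman, H.~Fu, N.~Gravin, and B.~Lucier.
Simultaneous auctions are (almost) efficient.
In \emph{STOC}, 2013.

\bibitem[FH25]{FH25}
U.~Feige and S.~Huang.
Concentration and maximin fair allocations for subadditive valuations.
arXiv:2502.13541, 2025.

\bibitem[GHS{\textsuperscript{+}}22]{GHS+22}
M.~Ghodsi, M.~Hajiaghayi, M.~Seddighin, S.~Seddighin, and H.~Yami.
Fair allocation of indivisible goods: Beyond additive valuations.
\emph{Artificial Intelligence}, 303, 2022.

\bibitem[KPW18]{KPW18}
D.~Kurokawa, A.~D. Procaccia, and J.~Wang.
Fair enough: Guaranteeing approximate maximin shares.
\emph{Journal of the ACM}, 65(2), 2018.

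\bibitem[LS26]{LS26}
B.~Li and A.~Sun.
Toward constant-factor maximin share guarantees for subadditive valuations.
arXiv:2611.05073, 2026.

\bibitem[MNP{\textsuperscript{+}}26]{MNP+26}
C.~MacRury, R.~Neogi, K.~Pashkovich, S.~Singla, S.~M. Sundaram, and C.~Swamy.
Efficient algorithms for online subadditive combinatorial allocations.
arXiv:2610.09050, 2026.

\bibitem[MT10]{MT10}
R.~A. Moser and G.~Tardos.
A constructive proof of the general Lov\'asz local lemma.
\emph{Journal of the ACM}, 57(2), 2010.

\bibitem[NPS24]{NPS24}
R.~Neogi, K.~Pashkovich, and C.~Swamy.
Budget-feasible mechanism design: Simpler, better mechanisms and general payment constraints.
In \emph{ITCS}, 2024.

\bibitem[Sio58]{Sio58}
M.~Sion.
On general minimax theorems.
\emph{Pacific Journal of Mathematics}, 8(1):171--176, 1958.

\bibitem[SS24]{SS24}
M.~Seddighin and S.~Seddighin.
Improved maximin guarantees for subadditive and fractionally subadditive fair allocation problem.
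\emph{Artificial Intelligence}, 327, 2024.

\bibitem[SS25]{SS25}
M.~Seddighin and S.~Seddighin.
Beating the logarithmic barrier for the subadditive maximin share problem.
In \emph{EC}, 2025. arXiv:2506.05613.

\end{thebibliography}

\end{document}
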